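\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title[Vortex patch polygons]{Vortex patch polygons for active scalar equations: from point vortices to contact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ equal patches which rotate rigidly in a regular polygonal arrangement, for the Euler and $\textnormal{(SQG)}_\beta$ equations with $\beta\in(0,1)$. For every $N\geq2$ we continue globally the known family of small patches close to the Thomson polygon. For the Euler equations and every $N\geq 20$, we prove that the branch reaches a rotating solution in which each patch touches its two neighbours, with right angles at the contact points. This is the limiting scenario which is conjectured for corotating pairs. Contact is also reached for $\textnormal{(SQG)}_\beta$ when $N$ is large. The proof combines degree theory with a balance law across circles centered at the origin.
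\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the fate of a rotating polygon of $N$ vortex patches when the patches grow. We consider the active scalar equations
\begin{equation}\label{eq}
\omega_t+(v\cdot\nabla)\omega=0,\qquad v=-\nabla^\perp K*\omega,\qquad
K(z)=\begin{cases}-\log|z|,&\beta=0,\\ (|z|^{-\beta}-1)/\beta,&\beta\in(0,1),\end{cases}
\end{equation}
in $\R^2=\mathbb C$. Up to the unit of time, these are the Euler equations for $\beta=0$ and the generalized surface quasi--geostrophic equations $\textnormal{(SQG)}_\beta$ for $\beta\in(0,1)$.

Equal point vortices at the vertices of a regular polygon, the Thomson polygon, rotate uniformly. Garc\'ia \cite{G} proved, for $N\geq2$ and $\beta\in[0,1)$, that they can be replaced by almost circular patches of area $\pi\varepsilon^2$, provided that $\varepsilon$ is small enough. The case $N=2$ is due to Hmidi and Mateu \cite{HM}. There are variational constructions in \cite{Tu,GGS}, an extension to $\beta\in[1,2)$ in \cite{CQZZ}, and one to general nondegenerate point vortex equilibria in \cite{HW}. All these results concern concentrated vortices.

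Large corotating patches were computed by Saffman and Szeto \cite{SS} and by Dritschel \cite{Dr}. According to Overman's conjecture, see \cite{Ov,GH}, the branch of corotating pairs ends when the patches touch with right angles. The closest rigorous result is due to Garc\'ia and Haziot \cite{GH}, who built on the work of Hassainia, Masmoudi and Wheeler \cite{HMW} for a single patch. For $N=2$ and $\beta=0$ they constructed a global curve along which the minimum of two quantities tends to zero: the distance between the patches, and the least angular fluid velocity on the boundary. Their theorem does not decide between the two possibilities and does not provide a limiting solution.

Singular relative equilibria have recently been obtained by direct methods. Touching counter--rotating pairs were found in \cite{HT,CJS} for the Euler equations and in \cite{BXX} for $\textnormal{(SQG)}_\beta$. Huang, Tong and Zheng \cite{HTZ} constructed a single $m$--fold rotating patch with right angles for every $m\geq12$. It is not known whether these solutions are limits of the classical branches, see \cite{HTZ,BXX}. We know of no earlier proof that a global bifurcation branch of patches in the plane reaches a state with corners.

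To state our result, take $0<a<b$ and a continuous function $g:[a,b]\to[0,\pi/N]$ with $g(a)=g(b)=0$ and $g\not\equiv0$. Set
$$
D_0=\{re^{i\theta}:\ a<r<b,\ |\theta|<g(r)\},\qquad D_j=e^{2\pi ij/N}D_0,\qquad D=\bigcup_{j=0}^{N-1}D_j,
$$
and $A=|D|$, $\mu=A^{-1}\one_D$, $\psi=K*\mu$. We write $f(r,\theta)$ for $f(re^{i\theta})$.

\begin{defi}
We call $D$ a \emph{polygon} if there are $\Omega,c_*\in\R$ such that
$$
\varphi:=\psi+\tfrac12\Omega|z|^2-c_*\qquad\text{satisfies}\qquad \varphi(r,g(r))=0,\quad r\in[a,b].
$$
A \emph{contact point} is a point $re^{i\pi/N}$ with $g(r)=\pi/N$. An \emph{axial point} is a point $r\in(a,b)$ with $g(r)=0$, or the point $b$ if $\varphi_r(b,0)=0$. The points of these two types are called \emph{singular}, and a polygon without them is \emph{regular}.
\end{defi}

Every polygon gives a weak solution $\mu(e^{-i\Omega t}z)$ of \eqref{eq}. A regular one consists of $N$ simply--connected $\mathscr C^1$ patches with disjoint closures. At a contact point two neighbouring patches touch. At an axial point a patch pinches off, or has a stagnation point at its outer tip. Dilating $D$ or changing the amplitude only changes $\Omega$, so we normalize
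$$
a=1-\delta,\qquad b=1+\delta,\qquad \delta\in(0,1).
$$
Convergence of polygons means convergence of $\delta$ and uniform convergence of $g$, extended by zero. We shall prove the following theorem.

\begin{theo}\label{main}
Let $\beta\in[0,1)$ and $N\geq2$. There is a connected set $\mathcal C$ of regular polygons with the following properties.
\begin{enumerate}
\item[(i)] For each small $\delta>0$ there is exactly one polygon with parameter $\delta$, and it belongs to $\mathcal C$. Up to scaling, these are the small patches of \cite{G}.
\item[(ii)] There is a sequence in $\mathcal C$ which either converges to a polygon with a singular point, or satisfies $a/b\to0$.
\item[(iii)] There are $N_0(\beta)$ and $C(\beta)$, with
$$N_0(0)=20,\qquad C(0)=8,$$
such that the following holds for $N\geq N_0(\beta)$. One has $b/a\leq e^{C(\beta)/N}$ on $\mathcal C$, and the sequence in \textnormal{(ii)} converges to a polygon with a contact point and no axial point. Thus the limit is a rotating solution made of $N$ Jordan domains, each touching its two neighbours.
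\item[(iv)] If $\beta=0$, every polygon has finitely many singular points, and the patches form right angles at each of them. Axial points can only occur if $b>\sqrt2\,a$.
\end{enumerate}
\end{theo}

In the notation of \cite{G}, let $\pi\varepsilon^2$ be the area of $D_0$ and $l$ its center of mass. By (iii), the ratio $\varepsilon/l$ takes on $\mathcal C$ every value between $0$ and its value at a touching configuration.

We do not settle the original case $N=2$ of Overman's conjecture. For $\beta=0$ and $2\leq N\leq19$, the theorem says that the branch reaches a solution with right angles, unless the patches approach each other at the origin. It does not say where the corners are. For $\beta>0$ we compute neither $N_0(\beta)$ nor the contact angle. We also do not prove that $\mathcal C$ is a curve, or that two neighbours touch at only one point.

Let us describe the proof for the Euler equations. The stream function is monotone in $\theta\in[0,\pi/N]$, so the boundary can only become singular on the symmetry rays. Degree theory then gives (ii), once we exclude that the patches collapse to curves. The main difficulty is to rule out axial points. Let $M(r)$ be the fraction of $D$ inside the circle of radius $r$. Integrating $\operatorname{div}(z\varphi)$ over that part of $D$, we find
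$$
\Big(1-\frac2N-\Theta\Big)M(1-M)\ \leq\ \frac{4Nr^2}{A}\int_0^{g(r)}\varphi(r,\theta)\,d\theta\ \leq\ \frac{\pi}{4N}\tan\Big(\frac\pi N\Big)\,(rM')^2 .
$$
Here $\Theta$ is the largest difference between the means of $2\Omega|z|^2$ over the outer and the inner parts of $D$. If $\Theta\leq1/2$, the first inequality prevents pinching. The two inequalities together force $M$ to grow fast, so that $D$ lies in a thin annulus. For $N\geq20$ this gives back $\Theta<0.49$, and therefore the bound on $\Theta$ propagates along the whole branch. The use of integral identities obtained by testing against vector fields goes back, for rotating patches, at least to \cite{GPSY}; see also \cite{GH}.

Section \ref{S2} contains the general estimates and Section \ref{S3} the compactness results. The branch is constructed in Section \ref{S4}. Sections \ref{S5} and \ref{S6} treat its end for the Euler and the $\textnormal{(SQG)}_\beta$ equations, respectively.

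\section{Vortex patch model}\label{S2}

In this section we collect the properties shared by all polygons. Unless otherwise stated, $c,C>0$ depend on $\beta$, on $N$, and on an upper bound $\delta_1<1$ for $\delta$. We write $d=|z-\zeta|$. Since $\nabla K(z)=-z|z|^{-2-\beta}$, potentials of bounded, compactly supported densities are locally $\mathscr C^{1,\sigma}$ for $\sigma<1-\beta$, and
\begin{equation}\label{radial}
2z\cdot\nabla K(z-\zeta)=-d^{-\beta}+(|\zeta|^2-|z|^2)\,d^{-2-\beta}.
\end{equation}
Moreover, $K$ is subharmonic off the origin. Define
$$
K_N(r,\rho,\theta)=\frac1N\sum_{j=0}^{N-1}K\big(r-\rho e^{i(\theta+2\pi j/N)}\big).
$$
The angular monotonicity of this kernel underlies the symmetrizations in \cite{Tu,GGS}. We need a quantitative form.

\begin{lem}\label{kernel}
For $r\neq\rho$, both $K_N$ and the corresponding average of $|z|^{-2-\beta}$ are increasing functions of $\cos N\theta$. For $r,\rho$ in a compact subset of $(0,\infty)$, the derivative of $K_N$ with respect to $\cos N\theta$ is at least some $c>0$, and
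\begin{equation}\label{Ktheta}
-\partial_\theta K_N\geq c\,\theta\,(\theta+|r-\rho|)^{-2-\beta},\qquad 0<\theta\leq\pi/(2N).
\end{equation}
\end{lem}

\begin{proof}
For $0<\theta<\pi/N$, the numbers $x_j=\cos(\theta+2\pi j/N)$ are the $N$ distinct roots of $T_N(x)=y$, where $T_N$ is the Chebyshev polynomial and $y=\cos N\theta$. For smooth $\Phi$, the mean value theorem for divided differences gives
$$
\frac{d}{dy}\sum_j\Phi(x_j)=2^{1-N}\sum_j\frac{\Phi'(x_j)}{\prod_{k\neq j}(x_j-x_k)}=\frac{2^{1-N}\Phi^{(N)}(x_*)}{(N-1)!},\qquad x_*\in(-1,1).
$$
In both our cases $\Phi'$ is a positive multiple of a negative power of $r^2+\rho^2-2r\rho x$, so $\Phi^{(N)}\geq c$. This proves the first two claims, and gives $-\partial_\theta K_N\geq c\theta$ for $\theta\leq\pi/(2N)$. In this range the sum of the terms with $j\neq0$ is smooth and even in $\theta$. Hence also $-\partial_\theta K_N\geq c\theta(\theta+|r-\rho|)^{-2-\beta}-C\theta$. A convex combination of the two bounds yields \eqref{Ktheta}.
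\end{proof}

Consequently, for any measurable profile $g$ with values in $[0,\pi/N]$, and for $0\leq\theta\leq\pi/N$,
\begin{equation}\label{mono}
\begin{split}
-A\psi_\theta(r,\theta)&=N\int_a^b\big[K_N(r,\rho,\theta-g(\rho))-K_N(r,\rho,\theta+g(\rho))\big]\rho\,d\rho\\
&\geq c\sin(N\theta)\int_a^b\sin(Ng(\rho))\,d\rho,
\end{split}
\end{equation}
locally uniformly in $r>0$.

\begin{pro}\label{basic}
A polygon defines a rotating weak solution of \eqref{eq}, and
$$
D=\{\varphi>0\}\cap\{a\leq|z|\leq b\},\qquad \Omega>0,\qquad \varphi_r(a,0)\geq\Omega a .
$$
The set $\{g>0\}$ is dense in $[a,b]$. On the graph of $g$, the gradient of $\varphi$ vanishes exactly at the singular points. In particular, regular polygons have $\mathscr C^1$ boundary.
\end{pro}

\begin{proof}
The description of $D$ follows from \eqref{mono}. The function $\varphi\one_{D_j}$ is Lipschitz with gradient $\one_{D_j}\nabla\varphi$. Hence $\operatorname{div}(\one_D\nabla^\perp\varphi)=0$, which is the equation in the rotating frame, and $\int_{D_j}\nabla\varphi=0$. Let $\mathbf e(z)=e^{2\pi ij/N}$ in the sector $|\arg z-2\pi j/N|<\pi/N$. From $\int\mathbf e\cdot\nabla\varphi\,d\mu=0$ we get
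\begin{equation}\label{Omega}
\Omega\int\mathbf e(z)\cdot z\,d\mu=\frac12\iint\big(\mathbf e(z)-\mathbf e(\zeta)\big)\cdot(z-\zeta)\,d^{-2-\beta}\,d\mu(z)\,d\mu(\zeta).
\end{equation}
The last integrand vanishes for points in the same sector and is positive for points in different sectors. Thus $\Omega>0$.

In $\{|z|<a\}$ the function $\psi$ is subharmonic, so $\psi(r,0)=\max_\theta\psi(r,\theta)$ is nondecreasing in $r$. This gives $\varphi_r(a,0)\geq\Omega a$. If $g$ vanished on an open interval, then $\varphi(r,0)=0$ there, and so $\Delta\varphi=r^{-2}\varphi_{\theta\theta}\leq0$ on that interval. But $\Delta\varphi\geq2\Omega$ outside $\overline D$.

Finally, $\varphi_\theta<0$ for $0<\theta<\pi/N$, while $\varphi_\theta=0$ on the two bounding rays. Since $\varphi(r,0)\geq0\geq\varphi(r,\pi/N)$ on $[a,b]$, the derivative $\varphi_r$ vanishes at singular points. The remaining claims follow.
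\end{proof}

Next we compare the angular and the radial widths of a patch.

\begin{lem}\label{width}
The number $g_*=\max g$ satisfies
$$
g_*^3\,(g_*+\delta)^{-2-\beta}\leq C\min\{\delta,\sqrt A\}^{1-\beta}.
$$
In particular, there is $H=H(\beta,N)\geq2$ such that $g_*<H\delta$ for every polygon.
\end{lem}

\begin{proof}
We have $A|\nabla\psi|\leq\int_Dd^{-1-\beta}d\zeta\leq CA^{(1-\beta)/2}$. Integrating the absolute value of \eqref{radial} over the annulus $a\leq|\zeta|\leq b$, we also get $A|\psi_r|\leq C\delta^{1-\beta}$ in that annulus. By Rolle's theorem, $\Omega r=-\psi_r(r,0)$ for some $r\in(a,b)$. Therefore $A|\varphi_r|\leq C\min\{\delta,\sqrt A\}^{1-\beta}$ in the annulus.

Put $t=g_*/8$. Choose $r_1<r_2$ with $g(r_1)=t$, $g(r_2)=2t$ and $t\leq g\leq2t$ on $[r_1,r_2]$. Then
$$
A[\varphi(r_1,t)-\varphi(r_1,2t)]=A[\varphi(r_2,2t)-\varphi(r_1,2t)]\leq C(r_2-r_1)\min\{\delta,\sqrt A\}^{1-\beta}.
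$$
For $\theta\in[t,2t]$ and $\rho\in(r_1,r_2)$, the bracket in \eqref{mono} at $r=r_1$ is at least
$$K_N(r_1,\rho,t)-K_N(r_1,\rho,2t)\geq ct^2(t+\delta)^{-2-\beta},$$
by \eqref{Ktheta}. Thus $A[\varphi(r_1,t)-\varphi(r_1,2t)]\geq c(r_2-r_1)t^3(t+\delta)^{-2-\beta}$, and the inequality follows. It gives $g_*\leq C\delta$ for $\delta\leq1/2$, and this bound is trivial for $\delta\geq1/2$.
\end{proof}

We come to the balance law. For $r\in(a,b)$ let $D_-=D\cap\{|z|<r\}$ and $D_+=D\cap\{|z|>r\}$. Denote by $\av{\cdot}$ and $\av{\cdot}_\pm$ the means over $D$ and $D_\pm$. Define
\begin{gather*}
M(r)=\mu(D_-),\qquad P(r)=\frac{4Nr^2}{A}\int_0^{g(r)}\varphi(r,\theta)\,d\theta,\\
Q(r)=\int_{D_-}\int_{D_+}(|\zeta|^2-|z|^2)\,d^{-2-\beta}\,d\mu(\zeta)\,d\mu(z),\qquad
E=(4-\beta)\varphi+\Big(2+\frac\beta2\Big)\Omega|z|^2 .
\end{gather*}
The function $M$ is $\mathscr C^1$ and strictly increasing, with $M'=2Nrg/A$. With $U_0=1+\beta c_*$, we have
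\begin{equation}\label{U}
U(z):=\int d^{-\beta}d\mu(\zeta)=1+\beta\psi=U_0+\beta\varphi-\tfrac12\beta\Omega|z|^2 .
\end{equation}
Let $q$ be the infimum, over $a\leq r<\rho\leq b$, of the mean in $\theta$ of $(\rho^2-r^2)|r-\rho e^{i\theta}|^{-2-\beta}$. For $\beta=0$ this is the Poisson kernel, and $q=1$. In general, the range $|\theta|\leq\rho-r$ shows that $q\geq c\delta^{-\beta}$, with $c$ independent of $N$.

\begin{pro}\label{balance}
Every polygon satisfies $\av E=U_0$ and, for $r\in(a,b)$,
\begin{gather}
P=Q+M\big(\av E_--U_0\big)=Q-M(1-M)\big(\av E_+-\av E_-\big),\qquad Q\geq qM(1-M),\label{bal}\\
2b\,\varphi_r(b,0)\leq E(b,0)-\av E-q,\label{tip}\\
P\leq\frac{F}{2N}\,(M')^2,\qquad\text{where }F(r)=A\max_\theta|\psi_\theta(r,\theta)|.\label{upper}
\end{gather}
\end{pro}

\begin{proof}
By \eqref{radial} and \eqref{U},
\begin{equation}\label{div}
2\operatorname{div}(z\varphi)=4\varphi+2z\cdot\nabla\varphi=E-U_0+\int(|\zeta|^2-|z|^2)\,d^{-2-\beta}d\mu(\zeta).
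\end{equation}
Integrate over $D_-$ against $\mu$. The left side gives $P$, by the divergence theorem for the Lipschitz field $z\varphi\one_D$ in $\{|z|<r\}$. The last kernel is integrable and antisymmetric, so it gives $Q$. This is the first identity in \eqref{bal}. Letting $r\to b$ we get $\av E=U_0$, and then the second identity.

Let $k$ be even, $2\pi/N$--periodic and nonincreasing on $[0,\pi/N]$, and let $0<t\leq\pi/N$. The mean of $k$ on $(-t,t)$ is at least its mean over a period. Moreover, $k*\one_{(-t,t)}$ has the same three properties, since its derivative is $k(\theta+t)-k(\theta-t)$. By Lemma \ref{kernel}, we can apply these facts to the rotation average of $d^{-2-\beta}$ for each pair of radii. This gives $Q\geq qM(1-M)$. It also shows that the integral in \eqref{div} is at most $-q$ at $z=b$, which proves \eqref{tip}.

Finally, $\int_0^g\varphi\,d\theta=-\int_0^g\theta\psi_\theta\,d\theta\leq Fg^2/(2A)$, which is \eqref{upper}.
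\end{proof}

We shall use twice the following elementary fact. The average of a $2\pi$--periodic function over $N$ equally spaced points differs from its mean by at most $1/N$ times its total variation.

\begin{lem}\label{U0}
One has $2\Omega a^2\leq U_0\leq C(1+\delta^{-\beta}/N)$, with $C$ independent of $N$.
\end{lem}

\begin{proof}
The first inequality follows from $\av E=U_0$. Together with \eqref{U}, it gives $U(r,0)\geq U_0/2$ for $a\leq r\leq\min\{b,\sqrt2a\}$. On the other hand, the angular mean of $d^{-\beta}$ is bounded because $\beta<1$. By the symmetry of $\mu$ and the fact just recalled,
$$
U(r,0)\leq C+\frac2N\int\big|r-|\zeta|\big|^{-\beta}d\mu(\zeta).
$$
It remains to average over the above interval, whose length is at least $c\delta$.
\end{proof}

\section{Compactness}\label{S3}

Here we show that polygons cannot degenerate while $\delta$ stays away from $1$. To include the limit $\delta\to0$, we use the coordinates
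$$
z_\delta(p)=(1+\delta\xi)e^{i\delta\eta},\qquad p=(\xi,\eta)\in B:=[-2,2]\times[-H,H].
$$
The patch $D_0$ becomes $S_\gamma=\{|\xi|<1,\ |\eta|<\gamma(\xi)\}$, where $\gamma(\xi)=g(1+\delta\xi)/\delta$. By Lemma \ref{width} it lies in
$$
R_\delta=[-1,1]\times[-h_\delta,h_\delta],\qquad h_\delta=\min\{H,\pi/(N\delta)\},\quad h_0=H.
$$
Set $k_0(p,p')=K(p-p')$ and, with $z=z_\delta(p)$ and $z'=z_\delta(p')$,
$$
k_\delta(p,p')=K\Big(\frac{z-z'}\delta\Big)+\delta^\beta\sum_{j=1}^{N-1}\Big[K(z-e^{2\pi ij/N}z')-K(1-e^{2\pi ij/N})\Big].
$$
For $\delta>0$ this is $N\delta^\beta K_N$ up to an additive constant. Given a function $f$ on $B$, let $\Pi_\delta f=f-\ell_0-\ell_1(\xi+\delta\xi^2/2)$, with $\ell_0,\ell_1$ chosen so that $\Pi_\delta f(\pm1,0)=0$. Define
$$
W_\delta[S]=\Pi_\delta\int_Sk_\delta(\cdot,p')(1+\delta\xi')\,dp'.
$$
For a polygon, $W_\delta[S_\gamma]=\delta^{\beta-2}A\,\varphi\circ z_\delta$.

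As $\delta\to0$, the maps $(z_\delta-1)/\delta$ tend smoothly to the identity and the sum in $k_\delta$ tends smoothly to zero. Hence the functions $W_\delta[S]$, for $0\leq\delta\leq\delta_1$ and $S\subset R_\delta$, are bounded in $\mathscr C^{1,\sigma}(B)$. They depend continuously in $\mathscr C^1(B)$ on $(\delta,\one_S)\in\R\times L^1$. For small $\delta$ the same is true for $S\subset B$. The analogue of \eqref{mono} at $\delta=0$ is
\begin{equation}\label{mono0}
-\partial_\eta W_0[S_\gamma]=\int_{-1}^1\big[K(\xi-\xi',\eta-\gamma(\xi'))-K(\xi-\xi',\eta+\gamma(\xi'))\big]d\xi'\geq c\eta\int_{-1}^1\gamma,
\end{equation}
for $0\leq\eta\leq H$.

\begin{pro}\label{area}
Polygons with $\delta\leq\delta_1$ satisfy $A\geq c\delta^2$.
\end{pro}

\begin{proof}
Suppose that $\delta_n\to\delta\in[0,\delta_1]$ and $A_n/\delta_n^2\to0$. By Lemma \ref{width}, $\gamma_n\to0$ uniformly. Let $\nu_n$ be the probability measure $N\mu_n|_{D_0}$ in the coordinates $p$. Along a subsequence, $\nu_n$ converges weakly to a probability measure $\nu$ on $[-1,1]\times\{0\}$, which we identify with $[-1,1]$.

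Since $F_n\leq CA_n^{(1-\beta)/2}$, inequality \eqref{upper} gives
$$
\int_{-1}^1\big(\delta_n^{1+\beta}P_n(1+\delta_n\xi)\big)^{1/2}d\xi\leq C(A_n/\delta_n^2)^{(1-\beta)/4}\longrightarrow0 .
$$
So we may assume that the integrand tends to zero almost everywhere. By \eqref{bal} and Lemma \ref{U0}, $\delta_n^{1+\beta}Q_n\leq\delta_n^{1+\beta}P_n+CM_n$. We keep in $Q_n$ only the pairs of points of $D_0$ and use lower semicontinuity. This yields
\begin{equation}\label{soft}
\iint_{\xi'<\xi<\xi''}(\xi''-\xi')^{-1-\beta}d\nu(\xi')\,d\nu(\xi'')\leq C\nu([-1,\xi))\qquad\text{for a.e. }\xi\in(-1,1).
\end{equation}

Next, the boundary condition and $\Omega_n>0$ give
$$
\int k_{\delta_n}\big((\xi,\gamma_n(\xi)),p'\big)\,d\nu_n(p')=\ell_{0,n}+\ell_{1,n}(\xi+\delta_n\xi^2/2),\qquad \ell_{1,n}<0.
$$
The kernels are bounded by $C|\xi-\xi'|^{-(1+\beta)/2}$ and converge uniformly away from $\xi=\xi'$. So the left side converges in $L^1(-1,1)$ to $V(\xi)=\int k_\delta(\xi,\xi')\,d\nu(\xi')$, and
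\begin{equation}\label{V}
V(\xi)=\ell_0+\ell_1(\xi+\delta\xi^2/2)\quad\text{a.e. in }(-1,1),\qquad \ell_1\leq0 .
\end{equation}
In particular $V$ is essentially bounded, so $\nu$ has no atoms and $\xi_0=\min\operatorname{supp}\nu<1$. Dividing \eqref{soft} by $\nu([-1,\xi))$ and letting $\xi\downarrow\xi_0$, we find
$$\int(\xi'-\xi_0)^{-1-\beta}d\nu(\xi')<\infty.$$

On the segment, $k_\delta(\xi,\xi')-K(\xi-\xi')$ is smooth. By scaling,
$$
\Big|\frac1t\int_0^tK(h-\tau)\,d\tau-K(h)\Big|\leq Cth^{-1-\beta},\qquad t,h>0.
$$
Dominated convergence now shows that, as $t\downarrow0$,
$$
\frac1t\int_{\xi_0}^{\xi_0+t}V=V(\xi_0)+\frac t2\int\partial_\xi k_\delta(\xi_0,\xi')\,d\nu(\xi')+o(t).
$$
By \eqref{V}, the last integral equals $\ell_1(1+\delta\xi_0)\leq0$. However, $\partial_\xi k_\delta(\xi,\xi')>0$ for $\xi<\xi'$. This is clear if $\delta=0$. If $\delta>0$, it holds because $K_N(r,\rho,0)-K(\rho)$ is, for $r<\rho$, a nonzero power series in $r$ with nonnegative coefficients. To see this, expand $-\log(1-z)$ or $(1-z)^{-\beta/2}(1-\bar z)^{-\beta/2}$ and average over the rotations. We have reached a contradiction.
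\end{proof}

The limit problem has only one solution. This is a variant of Fraenkel's theorem \cite{Fr}, which we prove by moving planes in the integral form of \cite{CLO}.

\begin{lem}\label{disc}
Let $\gamma:[-1,1]\to[0,H]$ be continuous, with $\gamma(\pm1)=0$ and $\gamma\not\equiv0$. If $W_0[S_\gamma]$ vanishes on the graph of $\gamma$, then $S_\gamma$ is the unit disc $\D$.
\end{lem}

\begin{proof}
Write $S=S_\gamma$, $V=K*\one_S$ and $W_0[S]=V-\ell_0-\ell_1\xi$. Since $\nabla K$ is odd, we have $0=\int_S\partial_\xi W_0[S]=-\ell_1|S|$. Now $V$ is strictly decreasing in $|\eta|$, and also in $|\xi|$ for $|\xi|\geq1$. Hence $S=\{V>\ell_0\}$ in the whole plane.

Fix a unit vector $e$, and let $p^\lambda$ be the reflection of $p$ in the line $p\cdot e=\lambda$. Let $\lambda_0$ be the least number such that the reflection of $S\cap\{p\cdot e>\lambda\}$ lies in $S$ for all $\lambda>\lambda_0$. The inclusion implies $V(p^\lambda)\geq V(p)$ for $p\cdot e>\lambda$, so by continuity it also holds for $\lambda_0$. Suppose that $S$ is not symmetric about this last line. Then the monotonicity of $K$ gives $V(p^{\lambda_0})>V(p)$ for $p\cdot e>\lambda_0$, and $e\cdot\nabla V<0$ on the line. As $V$ is $\mathscr C^1$ and $\overline S$ is compact, $V(p^\lambda)\geq V(p)$ persists on $S\cap\{p\cdot e>\lambda\}$ for $\lambda$ close to $\lambda_0$. This contradicts minimality.

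So $S$ is symmetric and convex in every direction, and is therefore a disc. Its center lies on the $\xi$--axis and $V(\pm1,0)=\ell_0$, whence $S=\D$.
\end{proof}

We set $u_0=W_0[\D]$.

\begin{pro}\label{compact}
Consider polygons with $\delta_n\to\delta<1$, and let $u_n=W_{\delta_n}[S_{\gamma_n}]$. If $\delta>0$, a subsequence converges to a polygon. If $\delta=0$, then $u_n\to u_0$ in $\mathscr C^1(B)$.
\end{pro}

\begin{proof}
Along a subsequence, $u_n\to u$ in $\mathscr C^1(B)$. We claim that $u(\xi,\cdot)$ is strictly decreasing on $[0,h_\delta]$ for $|\xi|\leq1$. If $\delta=0$, this follows from \eqref{mono0} and Proposition \ref{area}, since $u_n-W_0[S_{\gamma_n}]\to0$.

Let $\delta>0$. By Proposition \ref{area}, we may assume that $\mu_n$ converges weakly--$*$ in $L^\infty$ to a probability density. Then $\psi_n$ converges in $\mathscr C^1_{\rm loc}$, and so do $\Omega_n\to\Omega$ and $\varphi_n\to\varphi$. Passing to the limit in \eqref{Omega} gives $\Omega>0$, and therefore $\varphi_r(a,0)>0$. Suppose that $\int\sin(Ng_n)\to0$ along a subsequence. The bracket in \eqref{mono} vanishes for $g\in\{0,\pi/N\}$, so dominated convergence shows that $\varphi$ is radial. Since $\varphi(r,0)\geq0\geq\varphi(r,\pi/N)$ on $[a,b]$, it vanishes in the annulus, which contradicts $\varphi_r(a,0)>0$. The claim now follows from \eqref{mono}.

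If $\xi_n\to\xi$, every limit point of $\gamma_n(\xi_n)$ is a zero of $u(\xi,\cdot)$ in $[0,h_\delta]$, and this zero is unique. Hence $\gamma_n$ converges uniformly to a continuous function $\gamma$, which is not zero by Proposition \ref{area}. The function $u=W_\delta[S_\gamma]$ vanishes on its graph. For $\delta>0$ this defines a polygon, and for $\delta=0$ we apply Lemma \ref{disc}.
\end{proof}

\section{Global continuation of the point vortex polygon}\label{S4}

We now write the problem as a fixed point equation for the stream function. Let $X$ and $X_0$ be the subspaces of $\mathscr C^1(B)$ and $\mathscr C(B)$ of functions which are even in $\eta$ and vanish at $(\pm1,0)$. Let $\mathcal O\subset[0,1)\times X$ be the relatively open set of pairs $(\delta,u)$ such that
$$
u(\xi,0)>0\ \text{ for }|\xi|<1,\qquad u(\xi,h_\delta)<0\ \text{ for }|\xi|\leq1,\qquad \nabla u\neq0\ \text{ on }\{u=0\}\cap R_\delta .
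$$
On $\mathcal O$ define
$$
T(\delta,u)=W_\delta[S_\gamma],\qquad \gamma(\xi)=\big|\{\eta\in(0,h_\delta):\ u(\xi,\eta)>0\}\big|.
$$
The zero set of $u$ in $R_\delta$ has measure zero, so $T:\mathcal O\to X$ is continuous. Its range over $\{\delta\leq\delta_1\}$ is precompact.

By \eqref{mono} and \eqref{mono0}, a fixed point is strictly decreasing in $\eta\in[0,h_\delta]$. Hence $\gamma$ is continuous, $\gamma(\pm1)=0$, and $u(\xi,\gamma(\xi))=0$. By Proposition \ref{basic} and Lemma \ref{width}, the fixed points with $\delta>0$ therefore correspond exactly to the regular polygons, and the correspondence is continuous in both directions. By Lemma \ref{disc}, the only fixed point with $\delta=0$ is $u_0$.

\begin{pro}\label{local}
The Leray--Schauder index of $u_0$ as a fixed point of $T(0,\cdot)$ is $\pm1$. For each small $\delta>0$ there is exactly one polygon. It is regular, depends continuously on $\delta$, and is up to scaling the solution of \cite{G}.
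\end{pro}

\begin{proof}
Put $\kappa_n=\int_0^{2\pi}K(1-e^{i\tau})\cos(n\tau)\,d\tau$ for $n\geq1$. These classical coefficients are positive and satisfy
$$\kappa_{n+1}/\kappa_n=(n+\beta/2)/(n+1-\beta/2)<1;$$
see \cite{HH} for $\beta>0$, while $\kappa_n=\pi/n$ for $\beta=0$. The function $u_0$ is radial and decreasing. By the divergence theorem, its radial derivative on $\partial\D$ is $-\kappa_1$. Consider the compact operator on $X_0$ given by
$$
Lw=\frac1{\kappa_1}\Pi_0\int_0^{2\pi}K(\,\cdot-e^{i\tau})\,w(e^{i\tau})\,d\tau .
$$
If $w=Lw$, the Fourier modes $n\geq2$ of $w|_{\partial\D}$ vanish, because $\kappa_n\neq\kappa_1$. Since $w(\pm1,0)=0$, we get $w|_{\partial\D}=0$ and then $w=0$. Thus $I-L$ is invertible on $X_0$.

For $u$ close to $u_0$ in $X$, the set $\{u>0\}\subset B$ is bounded by a polar graph $\varrho_u(\tau)e^{i\tau}$ with $\varrho_u$ close to $1$. For small $\delta$ let $\widetilde T(\delta,u)=W_\delta[\{u>0\}]$. This agrees with $T(\delta,u)$ when $u$ is nonincreasing in $\eta\in[0,H]$.

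Take $\delta_n\to0$ and $u_n\neq v_n$ tending to $u_0$ in $X$. Set
$$
w_n=\frac{u_n-v_n}{\|u_n-v_n\|_\infty},\qquad y_n=\frac{\widetilde T(\delta_n,u_n)-\widetilde T(\delta_n,v_n)}{\|u_n-v_n\|_\infty}.
$$
The mean value theorem gives $(u_n-v_n)(\varrho_{v_n}e^{i\tau})=(\kappa_1+o(1))(\varrho_{u_n}-\varrho_{v_n})$. For $\varrho$ near $1$, the kernels $k_{\delta_n}(p,\varrho e^{i\tau})$ are uniformly integrable in $\tau$, and they converge uniformly away from the singularity. Hence, uniformly in $B$,
$$
y_n=\frac1{\kappa_1}\Pi_0\int_0^{2\pi}K(\,\cdot-e^{i\tau})\,w_n(\varrho_{v_n}(\tau)e^{i\tau})\,d\tau+o(1).
$$
It follows that
\begin{equation}\label{lin}
(y_n)\text{ is precompact in }X_0,\qquad\text{and}\qquad w_n\to w\text{ in }X_0\ \Longrightarrow\ y_n\to Lw.
\end{equation}
If $u_n$ and $v_n$ were both fixed points, then $w_n=y_n$, and \eqref{lin} would produce $w=Lw$ with $\|w\|_\infty=1$. So for small $\delta$ the map $\widetilde T(\delta,\cdot)$ has at most one fixed point in a fixed neighbourhood of $u_0$.

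To compute the index, choose a finite rank operator $L'$ on $X_0$ whose range consists of polynomials, so close to $L$ that $I-tL-(1-t)L'$ is invertible for all $t\in[0,1]$. For instance, compose $L$ with a Bernstein operator of high degree and with $\Pi_0$. Consider the homotopy
$$
u=tT(0,u)+(1-t)\big(u_0+L'(u-u_0)\big).
$$
For $\eta\geq0$ we have $\partial_\eta u_0\leq-c\eta$ and $|\partial_\eta L'w|\leq C\eta\|w\|_\infty$. Thus solutions near $u_0$ are nonincreasing in $\eta\geq0$, and $T=\widetilde T$ on them. If solutions $u_n\neq u_0$ converged to $u_0$, then \eqref{lin} with $v_n=u_0$ would give a nonzero $w=tLw+(1-t)L'w$. So the homotopy is admissible on a small ball, and the index is that of the invertible map $I-L'$, namely $\pm1$.

In particular, $T(\delta,\cdot)$ has a fixed point for every small $\delta$. By Proposition \ref{compact}, every polygon with small $\delta$ gives a fixed point near $u_0$. This proves uniqueness, and continuity follows by compactness.

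Finally, the patches of \cite{G} are symmetric about the real axis and are bounded by curves $l+\varepsilon(w+\varepsilon^{1+\beta}f(w))$, $|w|=1$, with $f$ bounded in $\mathscr C^1$. After normalization they become Jordan domains $S$ converging to $\D$, with $(\pm1,0)\in\partial S$, such that $u=W_\delta[S]$ vanishes on $\partial S$. Since $u$ is close to $u_0$, we get $S=\{u>0\}$. So $u$ is the unique fixed point of $\widetilde T(\delta,\cdot)$.
\end{proof}

Let $\widehat{\mathcal C}$ be the connected component of $(0,u_0)$ in the set of fixed points in $\mathcal O$. We define $\mathcal C=\widehat{\mathcal C}\setminus\{(0,u_0)\}$ and view it as a set of regular polygons. It is connected, because near $(0,u_0)$ the set $\widehat{\mathcal C}$ is an arc ending at that point.

\begin{theo}\label{global}
For $\beta\in[0,1)$ and $N\geq2$, the set $\mathcal C$ satisfies \textnormal{(i)} and \textnormal{(ii)} of Theorem \ref{main}.
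\end{theo}

\begin{proof}
Part (i) is Proposition \ref{local}. For (ii) we use the continuation argument of Leray and Schauder, as in \cite{Ra}. The set of fixed points is locally compact. If $\widehat{\mathcal C}$ were compact, it would have a bounded open neighbourhood, with closure in $\mathcal O\cap\{\delta<\delta_1\}$ for some $\delta_1<1$, whose boundary contains no fixed point. The degree of $I-T(\delta,\cdot)$ on the slices of this neighbourhood would not depend on $\delta$. But it is $\pm1$ at $\delta=0$ and zero at $\delta=\delta_1$.

So $\mathcal C$ contains a sequence without limit points in $\mathcal O$, and we may assume that $\delta_n\to\delta$. If $\delta=1$, then $a/b\to0$. Otherwise, Proposition \ref{compact} shows that $\delta>0$ and that a subsequence converges to a polygon. This polygon cannot be regular.
\end{proof}

\section{Touching polygon for Euler equations}\label{S5}

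Throughout this section $\beta=0$. Then $U_0=q=1$ and $E=4\varphi+s$, where $s=2\Omega|z|^2$. In particular $\av s\leq\av E=1$. Define
$$
\Theta=\sup_{a<r<b}\big(\av s_+-\av s_-\big).
$$
This quantity depends continuously on the polygon. Indeed, $\av s_-$ and $\av s_+$ are the means of $2\Omega(M^{-1})^2$ on $(0,M(r))$ and $(M(r),1)$, and the inverse function $M^{-1}$ varies continuously in the uniform norm.

We recall a consequence of Talenti's theorem \cite{Ta}: if $G\subset\R^2$ is bounded and open, $f\in H^1_0(G)$ and $-\Delta f\leq1$, then $f\leq|G|/(4\pi)$.

\begin{lem}\label{euler}
One has $4\varphi\leq2/N$ in $D$. If $N\geq3$, then $F(r)\leq\frac\pi2r^2\tan(\pi/N)$.
\end{lem}

\begin{proof}
In $D_0$ we have $-\Delta\varphi=2\pi/A-2\Omega\leq2\pi/A$, and $|D_0|=A/N$. This gives the first bound. Since $NK_N=-\log|r^N-\rho^Ne^{iN\theta}|$, formula \eqref{mono} gives
\begin{align*}
F(r)&\leq\int_0^\infty\log\left|\frac{r^N+\rho^N}{r^N-\rho^N}\right|\rho\,d\rho
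=r^2\sum_{k\text{ odd}}\frac2k\Big(\frac1{kN+2}+\frac1{kN-2}\Big)\\
&=r^2\sum_{k\text{ odd}}\frac{4N}{k^2N^2-4}=\frac\pi2r^2\tan\frac\pi N.\qedhere
\end{align*}
\end{proof}

The next proposition is the central estimate.

\begin{pro}\label{gap}
Let $N\geq20$. A polygon with $\Theta\leq1/2$ has no axial point, and satisfies
$$
b/a\leq e^{5\pi/(2N)},\qquad \Theta\leq e^{\pi/8}-1<0.49 .
$$
\end{pro}

\begin{proof}
By \eqref{bal} and Lemma \ref{euler},
$$
P\geq\Big(1-\frac2N-\Theta\Big)M(1-M)\geq\frac25M(1-M).
$$
Hence $g>0$ on $(a,b)$. Letting $r\to b$ in the definition of $\Theta$, we get $E(b,0)-\av E\leq s(b)-\av s\leq1/2$. So $\varphi_r(b,0)<0$ by \eqref{tip}, and there is no axial point.

For $N\geq20$ one has $\pi N\tan(\pi/N)\leq20\pi\tan(\pi/20)<10$. Thus \eqref{upper} and Lemma \ref{euler} give
$$
\frac25M(1-M)\leq P\leq\frac{10}{N^2}\Big(\frac{dM}{d\log s}\Big)^2 .
$$
Write $M=\sin^2(\alpha/2)$ with $\alpha\in[0,\pi]$. The last inequality becomes
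\begin{equation}\label{speed}
0\leq\frac{d\log s}{d\alpha}\leq\frac5N\leq\frac14,
\end{equation}
and integration gives $\log(b^2/a^2)\leq5\pi/N$.

It remains to estimate $\Theta$. Fix $r\in(a,b)$, and let $\alpha_0$ and $s_0$ be the values of $\alpha$ and $s$ at $r$. Under $\mu$, the variable $\alpha$ has density $\frac12\sin\alpha$. Hence
$$
\av{\alpha_0-\alpha}_-=\frac{\alpha_0-\sin\alpha_0}{1-\cos\alpha_0}\leq\frac{\alpha_0}2,\qquad\text{and by symmetry}\qquad\av{\alpha-\alpha_0}_+\leq\frac{\pi-\alpha_0}2 .
$$
Put $m=\pi/8$ and $t=1-\alpha_0/\pi$. By \eqref{speed} and Jensen's inequality, $\av s_-\geq s_0e^{-m(1-t)}$. Bounding $e^{(\alpha-\alpha_0)/4}$ by its chord on $[\alpha_0,\pi]$, we also get $\av s_+\leq s_0(1+e^{2mt})/2$. With $\Lambda=e^m-1$, it follows that
$$
\frac{\av s_+}{\av s_-}-1\leq e^m\cosh(mt)-1\leq\Lambda+t^2e^m(\cosh m-1)=\Lambda+\frac{t^2\Lambda^2}2 .
$$
Let $Y=\av s_+-\av s_-$. We have $\av s_-+(1-M)Y=\av s\leq1$ and $1-M=\sin^2(\pi t/2)\geq t^2$. Therefore
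$$
\frac1Y\geq\frac{\av s_-}Y+t^2\geq\frac1{\Lambda+t^2\Lambda^2/2}+t^2\geq\frac1\Lambda .
$$
So $\Theta\leq\Lambda=e^{\pi/8}-1$.
\end{proof}

For arbitrary $N$ the balance law still excludes axial points in an explicit range.

\begin{pro}\label{sqrt2}
Let $N\geq2$. If a polygon has an axial point, then $b>\sqrt2\,a$.
\end{pro}

\begin{proof}
If $\varphi_r(b,0)=0$, then \eqref{tip} gives $s(b)\geq2\geq2\av s>2s(a)$. If $g(r)=0$ with $r\in(a,b)$, then $P(r)=0$, and \eqref{bal} gives
$$
\av E_-=1-\frac QM\leq M,\qquad\av E_+=1+\frac Q{1-M}\geq1+M.
$$
Now $\varphi$ vanishes on the boundary of $D_0\cap D_+$, a set of area $(1-M)A/N$. By Talenti's bound, $4\varphi\leq2(1-M)/N\leq1-M$ in $D_+$. Hence $s(b)>\av s_+\geq2M\geq2\av s_->2s(a)$.
\end{proof}

We turn to the shape of the singularities. Right angles were derived formally in \cite{Ov}, and proved for Lipschitz rotating patches in \cite{WZZ}. The logarithmic mechanism behind them is known from the unstable obstacle problem \cite{ASW}. We do not know in advance that our boundaries are Lipschitz, but the angular monotonicity allows a short direct proof.

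\begin{pro}\label{corner}
At a singular point of modulus $r_0$, one has
$$
\lim_{r\to r_0,\ r\in(a,b)}\frac{r_0\,|g(r)-g(r_0)|}{|r-r_0|}=1 .
$$
Thus the patches form right angles there. The number of singular points is finite.
\end{pro}

\begin{proof}
Let $z_0$ be the point, and use the conformal coordinates $z=z_0e^{p}$, $p=x+iy$. Put
$$
f=\pm\frac{A\varphi}{2\pi r_0^2},\qquad k(x)=|g(r_0e^x)-g(r_0)|,\qquad G=\{|x|<x_0,\ |y|<k(x)\}.
$$
Here the sign is $+$ at an axial point and $-$ at a contact point, $g$ is extended by zero, and $x_0$ is small. Near the origin $f$ is even in $y$, and
$$
-\Delta f=e^{2x}(\one_G-\chi),\qquad f(0)=0,\qquad\nabla f(0)=0,\qquad f_y\leq-cy\ \text{ for }y\geq0,
$$
the last inequality by \eqref{mono}. The constant $\chi$ is $\Omega A/\pi$ or $1-\Omega A/\pi$. It is positive in both cases, since $\varphi>0$ in $D$ forces $-\Delta\varphi>0$ there. For $r_0e^x\leq b$ we have $f(x,k(x))=0$, and $G$ coincides locally with $\{f>0\}$. For the remaining $x$ we have $k(x)=0$.

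The function $f$ differs from the Newtonian potential of $e^{2x}\one_G$ by a smooth function. Hence
$$
f(p)=-\frac1{2\pi}\int_G\Big(\log\Big|1-\frac p{p'}\Big|+\operatorname{Re}\frac p{p'}\Big)e^{2x'}dp'+O(|p|^2).
$$
The region $|p'|\leq2|p|$ contributes $O(|p|^2)$. In the rest we expand the logarithm. The cubic remainder, the factor $e^{2x'}-1$ and the strip $|x'|\leq2|p|$ also contribute $O(|p|^2)$. Since $\int_{-k}^k(x+iy)^{-2}dy=2k/(x^2+k^2)$, we obtain
\begin{equation}\label{expansion}
f(p)=\lambda(|p|)(x^2-y^2)+O(|p|^2),\qquad\lambda(\varrho)=\frac1{2\pi}\int_{2\varrho<|x|<x_0}\frac{k(x)}{x^2+k(x)^2}\,dx .
\end{equation}

Suppose that the monotone function $\lambda$ is bounded. Then $|f|\leq C|p|^2$. Where $k(x)>0$ we have $0=f(x,k(x))\leq f(x,0)-ck(x)^2/2$, so $k(x)\leq C|x|$. It follows that $\int kx^{-2}dx<\infty$, and $G$ has density zero at the origin. Along a sequence $\varrho\to0$, the functions $\varrho^{-2}f(\varrho p)$ then converge in $\mathscr C^1_{\rm loc}$ to a solution of $\Delta f_0=\chi$ with $|f_0|\leq C|p|^2$. By Liouville's theorem and the symmetry, $f_0=c_1x^2-c_2y^2$. Here $c_2\geq0$, and so $c_1=c_2+\chi/2>0$. Thus $G$ contains discs of radius comparable to $\varrho$ centered at $-\varrho$. This contradicts the zero density.

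Therefore $\lambda(\varrho)\to\infty$. Evaluating \eqref{expansion} at $(x,k(x))$ gives $k(x)/|x|\to1$, which is the stated limit. In particular, singular points are isolated. They form a compact set, since they are the zeros of $\nabla\varphi$ on the graph of $g$. So there are finitely many.
\end{proof}

\begin{theo}\label{Theuler}
Let $\beta=0$. Then \textnormal{(iv)} of Theorem \ref{main} holds. If $N\geq20$, then $b/a\leq e^{8/N}$ on $\mathcal C$, and the sequence in \textnormal{(ii)} converges to a polygon without axial points whose neighbouring patches touch with right angles.
\end{theo}

\begin{proof}
Part (iv) is contained in Propositions \ref{sqrt2} and \ref{corner}. Let $N\geq20$. Since $\Theta\leq b^2/a^2-1$, we have $\Theta<1/2$ for small $\delta$. By Proposition \ref{gap}, the continuous function $\Theta$ never takes the value $1/2$. Hence $\Theta<1/2$ on the connected set $\mathcal C$, and $b/a\leq e^{5\pi/(2N)}\leq e^{8/N}$ there. The sequence of Theorem \ref{global} must therefore converge to a polygon with a singular point. This polygon has $\Theta\leq1/2$, so by Proposition \ref{gap} all its singular points are contact points.
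\end{proof}

\section{Touching polygon for generalized surface quasi--geostrophic equations}\label{S6}

We finally take $\beta\in(0,1)$. In this section $\delta\leq1/2$, and all constants depend only on $\beta$. The following lemma replaces Lemma \ref{euler}.

\begin{lem}\label{sqg}
One has $0\leq E\leq C(1+\delta^{-\beta}/N)$ in $\overline D$, and $F\leq CN^{\beta-1}$ on $[a,b]$.
\end{lem}

\begin{proof}
Let $z\in D$, let $z_0$ be a nearest point of $\partial D$, and let $G\subset D$ be the disc of center $z$ and radius $\varrho=|z-z_0|$. Outside $G$ we have $|\zeta-z|^{-\beta}\leq2|\zeta-z_0|^{-\beta}$. Moreover,
$$
\int_G|\zeta-z|^{-\beta}d\zeta\leq2\pi\varrho^{2-\beta}\leq4\int_G|\zeta-z_0|^{-\beta}d\zeta .
$$
Hence $U(z)\leq4U(z_0)\leq4U_0$, by \eqref{U}. Using \eqref{U} again and $2\Omega a^2\leq U_0$, we get $\varphi\leq CU_0$ and $E\leq CU_0$ in $\overline D$. The first claim now follows from Lemma \ref{U0}.

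As functions of $\theta$, the kernel $K(r-\rho e^{i\theta})$ and its derivative have total variation at most $C|r-\rho|^{-\beta}$ and $C|r-\rho|^{-1-\beta}$, respectively. The derivative has mean zero, and $K_N$ has period $2\pi/N$. By the fact recalled before Lemma \ref{U0},
$$
N\operatorname{osc}_\theta K_N\leq C\min\big\{|r-\rho|^{-\beta},\ N^{-1}|r-\rho|^{-1-\beta}\big\}.
$$
Inserting this in \eqref{mono} and integrating in $\rho$, we obtain $F\leq CN^{\beta-1}$.
\end{proof}

\begin{pro}\label{gapsqg}
There are $\delta_0\in(0,1/2)$, $N_1$ and $C_1$, depending only on $\beta$, with the following property. If $N\geq N_1$, a polygon with $\delta\leq\delta_0$ has no axial point and satisfies $\delta\leq C_1/N$.
\end{pro}

\begin{proof}
Recall that $q\geq c\delta^{-\beta}$. By Lemma \ref{sqg}, we can choose $\delta_0$ and $N_1$ so that $0\leq E\leq q/2$ in $\overline D$. Then \eqref{tip} gives $\varphi_r(b,0)<0$, while \eqref{bal} and \eqref{upper} give
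$$
c\delta^{-\beta}M(1-M)\leq P\leq CN^{\beta-2}(M')^2 .
$$
So there is no axial point, and
$$
\pi=\int_a^b\frac{M'\,dr}{\sqrt{M(1-M)}}\geq c\,(N\delta)^{1-\beta/2}.
$$
This is the required bound on $\delta$.
\end{proof}

\begin{theo}\label{Thsqg}
Let $\beta\in(0,1)$ and $N>\max\{N_1,C_1/\delta_0\}$. Then $b/a\leq e^{3C_1/N}$ on $\mathcal C$, and the sequence in Theorem \ref{main}\textnormal{(ii)} converges to a polygon with a contact point and no axial point.
\end{theo}

\begin{proof}
By Proposition \ref{gapsqg}, no polygon has $C_1/N<\delta\leq\delta_0$. The set $\mathcal C$ is connected and contains polygons with small $\delta$. Hence $\delta\leq C_1/N$ on $\mathcal C$, and $b/a\leq e^{3\delta}\leq e^{3C_1/N}$. The sequence of Theorem \ref{global} therefore converges to a polygon with $\delta\leq\delta_0$ and with a singular point. By Proposition \ref{gapsqg}, all its singular points are contact points.
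\end{proof}

Theorems \ref{global}, \ref{Theuler} and \ref{Thsqg} together prove Theorem \ref{main}.

\end{document}
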